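\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{H^2_{\C}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{On the spherical CR uniformizations given by triangle groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the manifold at infinity of the complex hyperbolic
$(p,q,r)$-triangle group with an accidental unipotent element, for all
$p\le q\le r$ with $3\le p\le 9$ and $4\le q<\infty$. It is the
complement of one, two or three explicit periodic orbits of the geodesic
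flow of the $(p,q,r)$-orbifold. For $p=3$ this confirms a conjecture of
Ma and Xie. We also prove Schwartz's discreteness conjecture for every
triple with $p\le 9$.
\end{abstract}

\maketitle

\section{Introduction}

Little is known about which 3-manifolds occur at infinity of complex
hyperbolic orbifolds. Even for an explicit discrete subgroup of
$PU(2,1)$, it is hard to predict the manifold it produces. We use the
terminology of~\cite{De}.

\begin{dfn}
Let $\Gamma\subset PU(2,1)$ be discrete, with only isolated fixed points
in $\HH$, and let $\Omega\subset S^3$ be its domain of discontinuity.
The {\bf manifold at infinity} of $\Gamma$ is $\Gamma\backslash\Omega$.
A representation of $\pi_1(M)$ onto $\Gamma$ gives a {\bf spherical CR
uniformization} of $M$ if $\Gamma\backslash\Omega$ is homeomorphic to $M$.
\end{dfn}

Most known examples with $M$ hyperbolic come from triangle groups. Let
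$3\le p\le q\le r\le\infty$, with $r\ge4$. A \emph{$(p,q,r)$-triangle
group} is a representation of the corresponding Coxeter group that sends
the generators to complex reflections $I_1,I_2,I_3$, where the pairs of
mirrors involved in
$$x_1=I_2I_3,\qquad x_2=I_3I_1,\qquad x_3=I_1I_2$$
meet at angles $\pi/p,\pi/q,\pi/r$. These representations depend on one
real parameter. Schwartz~\cite{S2} conjectured that they are discrete and
faithful exactly when neither $W_A=I_1I_3I_2I_3$ nor $W_B=I_1I_2I_3$ is
elliptic. For $p\le9$ the element $W_A$ is the first to become
elliptic~\cite{Gr}. We write $\Gamma(p,q,r;\infty)$ for the group
generated by $x_1,x_2$ when $W_A$ is unipotent.

Deraux~\cite{De} showed that the fundamental groups of \texttt{m009} and
\texttt{m015} both map onto $\Gamma(3,3,5;\infty)$ with cyclic unipotent
peripheral holonomy, so that such a representation need not be a
uniformization. He identified the manifold at infinity as \texttt{m009}.
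Further coincidences of this kind were found by Alexandre~\cite{Al}. Two
problems arise: to decide which groups $\Gamma(p,q,r;\infty)$ are
discrete, and to single out the right manifold for each of them. We
recall what is known.

Schwartz's conjecture holds for ideal triangles~\cite{GP,S1}, for $p$
sufficiently large~\cite{S3}, and for the triples
$(3,3,r)$~\cite{PWX,PW}, $(3,q,\infty)$~\cite{XWX} and
$(4,4,\infty)$~\cite{JWX}. The manifold at infinity is known for
$(3,3,r)$~\cite{DF,De,PW,Ac}, for $(3,4,4)$ and $(3,4,6)$~\cite{MX2}, for
$(3,4,\infty)$ and $(3,\infty,\infty)$~\cite{MX1}, for
$(4,4,r)$ with $r\ge5$~\cite{JWX,MX3} and for
$(4,\infty,\infty)$~\cite{MXX}. Quijas-Aceves~\cite{QA} has uniformized a
chain link with $p$ components for each $3\le p\le9$.

Let $O$ be the hyperbolic orbifold with cone points of orders $p,q,r$,
where order $\infty$ means a cusp. The conjugacy classes of
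$x_1x_2^{-1}$, $x_3x_1^{-1}$, $x_2x_3^{-1}$ determine periodic orbits
$K_1,K_2,K_3$ of the geodesic flow on the unit tangent bundle $T^1O$.
Note that $x_1x_2^{-1}$ is conjugate to $W_A$.

\begin{thm}\label{thm:main}
Let $3\le p\le 9$ and $4\le q<\infty$. Then $\Gamma(p,q,r;\infty)$ is
discrete, and gives a spherical CR uniformization of the hyperbolic
manifold
$$
\begin{cases}
T^1O\setminus K_1&\text{if }q<r\text{ or }p=3,\\
T^1O\setminus (K_1\cup K_2)&\text{if }3<p<q=r,\\
T^1O\setminus (K_1\cup K_2\cup K_3)&\text{if }p=q=r.
\end{cases}
$$
\end{thm}

For these groups, this answers a question of Falbel, Guilloux and
Will~\cite{FGW}, who asked whether the manifold at the end of a
deformation is related to the complement of periodic orbits. The proof
requires control of the whole deformation, and yields the following.

\begin{thm}\label{thm:schwartz}
For $3\le p\le 9$ and all $q,r$, a $(p,q,r)$-triangle group is discrete
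and faithful if and only if $W_A$ is not elliptic.
\end{thm}

The bound on $p$ is optimal for this statement, because $W_B$ is elliptic
in the $(p,\infty,\infty;\infty)$ group when $p\ge10$, see~\cite{LP}. We
do not settle Schwartz's conjecture for $p\ge10$.

Let $M_4$ be the exterior of the four-component chain link of~\cite{MPR},
and $N$ the magic manifold of~\cite{MP}, with the slope conventions of
those papers.

\begin{thm}\label{thm:fill}
In the first case of Theorem~\ref{thm:main}, the manifold at infinity is
the Dehn filling $M_4(2-p,1-r,2-q)$. For $p=3$ it is $N(q-2,r-2)$. A cusp
is left unfilled when $r=\infty$.
\end{thm}

The statement for $p=3$ was conjectured by Ma and Xie,
see~\cite[Conjecture~1.9]{MX2} and~\cite[Conjecture~6.3]{MXX}. Finally,
the coincidence between \texttt{m009} and \texttt{m015} is a general
phenomenon.

\begin{cor}\label{cor:wrong}
Let $3\le p\le9$ and $r<\infty$. There are infinitely many one-cusped
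hyperbolic 3-manifolds whose fundamental group maps onto the discrete
group $\Gamma(p,q,r;\infty)$ with cyclic unipotent peripheral holonomy,
and which are not its manifold at infinity.
\end{cor}

As in~\cite{PWX}, we use a Dirichlet domain centered at an elliptic fixed
point, here that of $x_1$. Its combinatorics depend on $q$ and $r$, and we
never determine them. Instead, one identity (Lemma~\ref{lem:id}) shows
that the faces belonging to different finite dihedral subgroups do not
interfere. To find the manifold, we follow the arcs of $\C$-circles
introduced in~\cite{FGW} from the Fuchsian group to the end of the
deformation.

The case $q=3$ of Theorem~\ref{thm:schwartz} is in~\cite{PWX,PW}. The
``only if'' part holds because $W_A$ has infinite order in the Coxeter
group. So we assume from now on that $3\le p\le 9$, $q\ge4$, and $W_A$ is
not elliptic.

\section{Complex hyperbolic geometry and triangle groups}

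\subsection{Normal form}
We use the ball model. The reflection with unit polar vector $n$ is
$x\mapsto x-2\la x,n\ra n$. Put $\theta=\pi/p$, $S=\sin^2\theta$ and
$o=(0,0,1)$. For $k\in\Z/p$, let $R_k$ be the reflection with polar vector
$n_k=(-\sin k\theta,\cos k\theta,0)$. We may assume $I_2=R_0$ and
$I_3=R_1$. These generate a dihedral group $D$ of order $2p$. Write
$J=I_1$, with polar vector $v=(U,\sqrt a)$, where $U\in\C^2$,
$|U|^2=1+a$ and $a>0$. Set
$$c_k=|\la U,n_k\ra|,\qquad s_k^2=1-c_k^2,\qquad \rho_k=s_k^2/c_k^2 .$$
The last two numbers may be negative. The product $JR_k$ is elliptic,
unipotent or loxodromic according as $c_k<1$, $c_k=1$ or $c_k>1$. We have
$c_0=\cos\frac\pi r$, $c_1=\cos\frac\pi q$ and $W_A=JR_2$, so that
$\varepsilon=c_2^2-1\ge0$.

In terms of the angular invariant $t$, one has
$c_2=|2c_1\cos\theta+c_0e^{it}|$. Up to conjugation and complex
conjugation, our groups therefore form an analytic arc $\Delta_t$,
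$0\le t\le t_A$. The group $\Delta_0$ is $\R$-Fuchsian, and
$\varepsilon=0$ only for $t=t_A$.

With $\Lambda=|U_1^2+U_2^2|/(1+a)\in[0,1]$, we can write
\begin{equation}\label{eq:sin}
c_k^2=\tfrac{1+a}2\bigl(1-\Lambda\cos(2(k-k_0)\theta)\bigr).
\end{equation}
Since $c_1\le c_0\le c_2$, we may take $k_0\in[\frac12,1]$. Hence
$c_k\ge c_2$ for $k\ne0,1$. If $q<\infty$, equality holds only for $k=2$,
and for $k=-1$ when $q=r$. Formula~\eqref{eq:sin} also gives
\begin{gather}
\Lambda\cos\theta\le (a-1+2s_1^2)/(1+a),\label{eq:Lambda}\\
c_{k-j}^2+c_{k+j}^2-2\cos(2j\theta)\,c_k^2=2(1+a)\sin^2j\theta.\label{eq:three}
\end{gather}
Put $Z=(1+2a)S$. Taking $j=k=1$ in~\eqref{eq:three}, we get
\begin{equation}\label{eq:Z}
\begin{split}
Z&=3S-s_0^2+2s_1^2(1-2S)+\varepsilon\\
&=4s_1^2c_1^2+(S-s_1^2)(3-4s_1^2)+(s_1^2-s_0^2)+\varepsilon .
\end{split}
\end{equation}
So $Z\ge4s_1^2c_1^2+\varepsilon$, and $Z\ge1$ if $p\le4$. We have
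$Z>4s_1^2c_1^2$, and $Z>1$ for $p\le4$, except when $p=q=r$ and
$\varepsilon=0$. We call this the \emph{critical equilateral case}.

\subsection{Vertices, edges and polygons}
Let $G$ be the abstract Coxeter group. The \emph{vertices} are the cosets
in $G/D$, and we write $o$ for $D$. The \emph{edges} are the translates of
$e=\{o,Jo\}$. For $l=0,1$, the orbit $P_l$ of $o$ under $\la J,R_l\ra$ is
an $r$-gon, respectively a $q$-gon. When it is finite, its translates are
called \emph{polygons}. Edges and polygons are \emph{cells}, and two
distinct vertices in a common cell are \emph{neighbors}.

There are $2p$ edges $ge$ at $o$, with $g\in D$. The \emph{parity} of $ge$
is $\det g$. A polygon at $o$ contains two of these edges, of opposite
parities. Its vertices that lie on neither edge are called \emph{far}.
Any polygon at $o$, together with one of its two edges at $o$, is moved by
$D$ to some $(P_l,e)$.

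Each vertex $z$ determines a unit negative vector, up to phase. For $x$ in
the closed ball, put $F(z)=F_x(z)=|\la x,z\ra|^2/(1+a)$. For an edge $e'$
at $o$, let $F(e')$ be the value at its other endpoint, and define
$$H_{e'}=\{x: F(e')\le F(o)\}.$$
For a polygon $P$ at $o$, let $E(P)$ be the set of $x$ such that
$F\ge F(o)$ on both edges of $P$ at $o$, and $F(z)\le F(o)$ for some far
vertex $z$ of $P$.

\subsection{The basic identity}
Let $(u,u')$ be an orthonormal basis of $\C^2$ with $u=U/|U|$. Put
$\tau=\sqrt{a/(1+a)}$ and $\nu=1+\tau^2$. Each point of the closed ball has
a unique lift
$$x=\sqrt{1+a}\,(\tau u,1)-\sigma v+w(u',0),\qquad |\sigma|^2+|w|^2\le1,$$
and $J$ acts by $\sigma\mapsto-\sigma$. We have
$\la x,n_k\ra=\la U,n_k\ra(\Theta_k-\sigma)$, where
$$\Theta_k=\tau+\zeta_kw,\qquad \zeta_k=\frac{\la u',n_k\ra}{\la U,n_k\ra},
\qquad|\zeta_k|^2=\rho_k+\tau^2 .$$
Expanding a $2\times2$ determinant gives, for $k\neq l$,
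\begin{equation}\label{eq:sep}
\nu|\zeta_k-\zeta_l|^2=\frac{(1+2a)\sin^2((k-l)\theta)}{c_k^2c_l^2}
\ge\frac Z{c_k^2c_l^2}.
\end{equation}
Finally, set
$$X=2\tau\RE\sigma,\quad \delta=\tau^2(1-|\sigma|^2-|w|^2),\quad
\gamma_k=\nu|\Theta_k|^2-\rho_k|w|^2,\quad B_k=4c_k^2-1 .$$

\begin{lem}\label{lem:id}
We have $F(e)-F(o)=2X$ and, for every $k$,
\begin{equation}\label{eq:odd}
F(R_ke)-F(e)=4c_k^2\bigl(\gamma_k+\delta-X+\tau^2B_k|\sigma-\Theta_k|^2\bigr).
\end{equation}
Suppose $P_l$ is an $n$-gon, with vertices $z_0=o$, $z_1=Jo,\dots,z_{n-1}=R_lJo$
in cyclic order, and drop the index $l$. For $2\le j\le n-1$, put
$\lambda=\lambda_j=\tan\frac\pi n\cot\frac{(j-1)\pi}n$. Then $F(z_j)-F(o)$
is a positive multiple of $\lambda X+\gamma+\delta+\tau^2Q_\lambda$, where
$$(1+\lambda)Q_\lambda=(1-\lambda)|\sigma-\Theta|^2
+\frac{2(1+2\lambda-\rho)}{\rho+\lambda^2}\,|\Theta+\lambda\sigma|^2 .$$
\end{lem}

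The $\lambda_j$ decrease from $\lambda_2=1$ to
$\lambda_{n-2}=\frac{3\rho-1}{3-\rho}$ and $\lambda_{n-1}=\frac{\rho-1}2$.
In particular $1+\lambda>0$ and $Q_\lambda\ge0$. For $j=2$ and $j=n-1$ we
get $Q_\lambda=B|\sigma+\Theta|^2$ and $Q_\lambda=B|\sigma-\Theta|^2$.

\begin{proof}
Put $L(z)=-\la x,z\ra/\sqrt{1+a}$. Then $L(o)=1-\tau\sigma$,
$L(Jo)=1+\tau\sigma$ and
$L(R_kJo)=1+\tau\sigma+4c_k^2\tau(\Theta_k-\sigma)$. Using
$Jz_j=z_{1-j}$ and $R_lz_j=z_{-j}$, induction gives
$L(z_j)=1+\tau(A\Theta+A'\sigma)$, where, with $\vartheta=\pi/n$,
$$A=\frac{2\cos\vartheta\,\sin j\vartheta\,\sin(j-1)\vartheta}{\sin^2\vartheta}
=\frac{2(1+\lambda)}{\rho+\lambda^2},\qquad
A'=\frac{\sin(2j-1)\vartheta}{\sin\vartheta}=\lambda A-1 .$$
For every $k$, the expression for $L(R_kJo)$ has the same form, with
$\lambda=(\rho_k-1)/2$ and $A=4c_k^2$. From
$|\Theta-\tau|^2=(\rho+\tau^2)|w|^2$ we get
$2\tau\RE\Theta=|\Theta|^2-\rho|w|^2+\tau^2|\sigma|^2+\delta$. Substituting
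this, we find that $(|L|^2-|L(o)|^2)/A$ equals
$$\lambda X+\gamma+\delta+\tau^2\bigl((3-\rho A)|\sigma|^2+(A-1)|\Theta|^2
+2A'\RE\Theta\bar\sigma\bigr).$$
Comparing coefficients shows that the last bracket is $Q_\lambda$.
\end{proof}

\section{Intersections of half-spaces}

Call $x\in S^3$ \emph{singular} if it is fixed by a conjugate of a
parabolic element $JR_k$ or, in the critical equilateral case, by a
conjugate of $I_2I_1I_3I_1$. The latter is then the image of $W_A$ under
the cyclic symmetry of the triangle, so it is parabolic too. All other
points of the closed ball are \emph{regular}. The goal of this section is
the following.

\begin{prop}\label{prop:key}
Let $x$ be regular.
\begin{enumerate}
\item If $x\in H_{e'}\cap H_{e''}$ with $e'\ne e''$, then $e'$ and $e''$ lie
in a common polygon.
\item If $x\in E(P)$, then every neighbor $z$ of $o$ with $F(z)\le F(o)$
lies in $P$.
\end{enumerate}
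Outside the critical equilateral case, (2) holds for singular points as well.
\end{prop}

\subsection{Edges of the same parity}
Put $\mu=0$ if $p\le4$. If $p\ge5$, put $\mu=s_1^2/(1+s_1^2)$ when $q\ge6$.
When $p=q=5$, put $\mu=0.203$ if $a\ge0.86$, and $\mu=0.187$ otherwise.
By~\eqref{eq:Z}, for $p=5$ the case $a<0.86$ occurs only if $q=r=5$. We
enlarge $H_e$ to
$$\widehat H_e=\{x: X\le2\mu(1-|\sigma|^2)\},$$
and set $\widehat H_{ge}=g\widehat H_e$.

\begin{lem}\label{lem:even}
If $e'\ne e''$ have the same parity, then
$\widehat H_{e'}\cap\widehat H_{e''}=\emptyset$.
\end{lem}

\begin{proof}
Write $x=(\xi,1)$ and $b=\la\xi,u\ra$, so that $\sigma=(\tau-b)/(1-\tau b)$.
Put $\alpha=\mu/a$ and $\chi=1/(4a(1+a))$. Then $\widehat H_e$ is given by
$$(1+\alpha)|b|^2-2\sqrt{1+\chi}\,\RE b+1-\alpha\le0 .$$
Let $g\in D$ be a nontrivial rotation, of angle $2\varphi$. Then
$\sin^2\varphi\ge S$, $\RE\la u,gu\ra=\cos2\varphi$, and
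$1-|\la u,gu\ra|^2=4Y$, where $Y=\Lambda^2\sin^2\varphi\cos^2\varphi$.

For $d>0$, add the inequalities defining $\widehat H_e$ and
$\widehat H_{ge}$ to the inequality $2d(|\xi|^2-1)\le0$. The left side of
the sum is a quadratic function of $\xi\in\C^2$, with minimum
$$2(1-\alpha-d)-\frac{2(1+\chi)\bigl((1+\alpha)Y+d\cos^2\varphi\bigr)}
{(1+\alpha)^2Y+(1+\alpha)d+d^2}.$$
It suffices to make this positive, that is, to have
$$1>\chi\cot^2\varphi+\frac{(d+\alpha)^2}{\sin^2\varphi}
+(1+\alpha)\Lambda^2\cos^2\varphi\Bigl(1+\alpha+\frac{\chi+\alpha^2}d\Bigr).$$
The worst case is $\varphi=\theta$, and we may replace $\mu$ by an upper
bound. Let $y\in[s_1^2,\frac12]$, take $d=\eta/(1+a)$,
use~\eqref{eq:Lambda} and multiply by $(1+a)^2$. With $a'=1+1/a$, it is
enough that
\begin{equation}\label{eq:num}
4(1-y)(a+y)>\frac{a'\cot^2\theta}4+\frac{(\eta+\mu a')^2}S
+M\,\frac{(a-1+2y)^2}a,
\end{equation}
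where
$$M=\mu\Bigl(2+\frac\mu a\Bigr)
+\frac1\eta\Bigl(1+\frac\mu a\Bigr)\Bigl(\frac14+\mu^2a'\Bigr).$$
Both $a'$ and $M$ are nonincreasing in $a$, and $(a-1+2y)^2/a$ has
derivative at most $1$. So if~\eqref{eq:num} and $M\le4(1-y)$ hold at
$a=a_0$, then \eqref{eq:num} holds for all $a\ge a_0$.

By~\eqref{eq:Z} we have $a\ge1+s_1^2(1-4S)/(2S)$. This gives the lower
bounds $a_0$ in Table~\ref{tab}, and in each row both conditions hold at
$a_0$.
\end{proof}

\begin{table}[htbp]
\centering
\begin{tabular}{cc|cccc|ccc}
$p$&case&$y$&$\mu$&$a_0$&$\eta$&$M$&left&right\\\hline
3&all&0.5&0&$1/3$&0.125&2&1.66&1.03\\
4&all&0.5&0&0.5&0.125&2&2&1.79\\
5&$a<0.86$&0.3455&0.187&0.809&0.185&2.602&3.02&2.92\\
5&$a\ge0.86$&0.3455&0.203&0.86&0.2&2.550&3.15&3.11\\
6&all&0.25&0.2&1&0.16&2.915&3.75&3.49\\
7&all&0.189&0.159&1&0.125&3.131&3.85&3.65\\
8&$q=8$&0.147&0.128&1.2&0.1&3.369&4.59&4.13\\
8&$q\ge9$&0.117&0.105&1&0.1&3.228&3.94&3.75\\
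9&$q=9,10$&0.117&0.105&1.217&0.09&3.479&4.71&4.70\\
9&$11\le q\le15$&0.08&0.074&1.098&0.08&3.629&4.33&4.25\\
9&$q\ge16$&0.039&0.037&1&0.07&3.820&3.99&3.98
\end{tabular}
\medskip
\caption{Inequality~\eqref{eq:num} at $a=a_0$. The left side is rounded
down; $M$ and the right side are rounded up.}\label{tab}
\end{table}

\subsection{Far vertices}
Let $x\in E(P)$, where $P$ is an $n$-gon. Choose one of the two edges of
$P$ at $o$, move the pair to $(P_l,e)$, and drop the index $l$. Then
$X\ge0$. By Lemma~\ref{lem:id}, for some $\lambda=\lambda_j$ with
$2\le j\le n-2$, and for $\lambda'=(\rho-1)/2$, we have
\begin{align}
\lambda X+\gamma+\delta+\tau^2Q_\lambda&\le0,\label{eq:far}\\
\lambda'X+\gamma+\delta+\tau^2B|\sigma-\Theta|^2&\ge0.\label{eq:near}
\end{align}

\begin{lem}\label{lem:ring}
\begin{enumerate}
\item For either choice of edge, $\rho X+\gamma\le0$.
\item If $p\ge5$, the edge can be chosen so that $x\in\widehat H_e$ and one
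of the following holds: $\lambda=1$; or $n\ge6$ and
$X+L\nu|\Theta|^2\le2\rho|w|^2$ for some $L>3$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This follows from~\eqref{eq:far} if $\lambda\ge\rho$. Otherwise subtract
$\rho-\lambda$ times \eqref{eq:near} from $\rho-\lambda'$
times~\eqref{eq:far}. Since $B=(3-\rho)/(1+\rho)$, we get
$$(\lambda-\lambda')(\rho X+\gamma+\delta)+
\frac{(2\lambda+1-\rho)\bigl((3-\rho)\lambda+1-3\rho\bigr)}{2(1+\lambda)(1+\rho)}\,
\tau^2|\sigma-\Theta|^2\le0 .$$
The fraction is nonnegative, because $\lambda\ge\lambda_{n-2}>\lambda'$.

(2) To get $x\in\widehat H_e$, it suffices to prove $X\le2\mu|w|^2$.

Suppose $n=5$, and choose the edge so that the given far vertex is $z_2$.
Then $\lambda=1$, $\lambda'=2-\sqrt5$, $\rho=5-2\sqrt5$ and
$B=(1+\sqrt5)/2$. For $0<d<1$, subtract $1-d$ times~\eqref{eq:near} from
$1+d$ times~\eqref{eq:far}:
$$\bigl(1+d+(1-d)|\lambda'|\bigr)X+2d(\nu+\tau^2B)|\Theta|^2+2d\tau^2B|\sigma|^2
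+4\tau^2B\RE\Theta\bar\sigma\le2d\rho|w|^2 .$$
The Hermitian form in $(\Theta,\sigma)$ is nonnegative when
$d^2\ge Ba/(1+2a+Ba)$. This allows $d=0.67$ always, and $d=0.6$ when
$a<0.86$. These values give $X\le0.406|w|^2$ and $X\le0.374|w|^2$
respectively, as required.

Suppose $n\ge6$, so that $s^2\le\frac14$ and $\rho\le\frac13$. Choose the
edge so that $F(e)\le F(R_le)$. Put $K_0=2c^2/(1+s^2)\in[1,2]$. Then
$K_0\rho\le2\mu$, so it is enough to show $X\le K_0\rho|w|^2$. If
$\lambda=1$, this follows from~\eqref{eq:far}. Otherwise
$\lambda\le\lambda_3=(1-\rho)/2$. By~\eqref{eq:odd}, our choice of edge
means that $X-\gamma-\delta-\tau^2B|\sigma-\Theta|^2\le0$. For $K\in[1,2]$,
add $1-K\lambda$ times this inequality to $K+1$ times \eqref{eq:far}.
With $\phi=\sigma-\Theta$ and $\psi=\Theta+\lambda\sigma$, we obtain
\begin{equation}\label{eq:comb}
(1+\lambda)^2(X+K\gamma)+\tau^2\bigl(C_1|\psi|^2+C_2|\phi|^2\bigr)\le0,
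\end{equation}
where
$$C_1=\frac{2(K+1)(1+2\lambda-\rho)}{\rho+\lambda^2}>0,\qquad
C_2=(K+1)(1-\lambda)-B(1-K\lambda)(1+\lambda).$$
Note that $(1+\lambda)\Theta=\psi-\lambda\phi$.

Take $K=2$. Since $B\le3$, we have $C_2\ge6\lambda^2$. The Cauchy--Schwarz
inequality gives
$$C_1|\psi|^2+C_2|\phi|^2\ge\frac{|\psi-\lambda\phi|^2}{1/C_1+1/6}
=6(1+2\lambda-\rho)|\Theta|^2\ge4(1+\lambda)^2|\Theta|^2 .$$
The last step says that $1+2\lambda-2\lambda^2-3\rho\ge0$. This function of
$\lambda$ is concave. At $\lambda_{n-2}$ it equals
$(1-3\rho)(1+\rho)^2/(3-\rho)^2\ge0$, and at $\lambda_3$ it equals
$2-4\rho-(1-\rho)^2/2>0$. So~\eqref{eq:comb} gives the required inequality
with $L=2+4\tau^2/\nu$. We have $L>3$ because $a>\frac12$.

Now take $K=K_0$. Since $\nu\ge2\tau^2$, inequality~\eqref{eq:comb} gives
$X\le K\rho|w|^2$ as soon as
$$C_1|\psi|^2+2K|\psi-\lambda\phi|^2+C_2|\phi|^2\ge0 .$$
Using $B=3-4s^2$, one computes
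$$(1+s^2)C_2=4s^4-12s^2c^2\lambda+2c^2(3-4s^2)\lambda^2
=(2s^2-3c^2\lambda)^2-c^2(3-s^2)\lambda^2 .$$
So $C_2\ge0$ if $\lambda\le0$, and $C_2\ge-\frac32K\lambda^2$ always. If
$0\le\lambda\le\frac12$, then $C_1\ge6K$. Indeed
$2(K+1)\lambda\ge3K\lambda^2$, and $(K+1)(1-\rho)\ge3K\rho$ amounts to
$(3-s^2)(1-2s^2)\ge6s^2c^2$, which holds for $s^2\le\frac14$. Finally
$6K|\psi|^2+2K|\psi-\lambda\phi|^2\ge\frac32K\lambda^2|\phi|^2$.
\end{proof}

\begin{lem}\label{lem:dom}
Let $x\in E(P)$, and in the critical equilateral case assume $x$ regular.
Take either edge if $p\le4$, and the edge of Lemma~\ref{lem:ring}(2) if
$p\ge5$. Then:
\begin{enumerate}
\item $F(R_ke)>F(e)$ for all $k\ne l$;
\item if $e$ lies in a second polygon, then $F>F(o)$ at all its far vertices.
\end{enumerate}
\end{lem}

\begin{proof}
In each case we have an inequality
$X+L\nu|\Theta_l|^2\le K\rho_l|w|^2$ with $L>0$. It forces $w\ne0$. Since
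$|\Theta_k|^2+L|\Theta_l|^2\ge\frac L{1+L}|\Theta_k-\Theta_l|^2$,
formula~\eqref{eq:sep} gives, for $k\ne l$,
$$\gamma_k-X\ge\frac{|w|^2}{c_k^2c_l^2}\,\Phi,\qquad
\Phi=\frac{LZ}{1+L}-Ks_l^2c_k^2-s_k^2c_l^2 .$$
Recall that $s_k^2,s_l^2\le s_1^2\le\frac12$. In the last two cases below,
we bound $\Phi$ by increasing first $s_k^2$, and then $s_l^2$, to $s_1^2$.
\begin{itemize}
\item If $p\le4$, Lemma~\ref{lem:ring}(1) gives $K=L=1/\rho_l$, and
$\Phi=c_l^2(Z-1)$.
\item If $\lambda=1$, then \eqref{eq:far} gives $K=L=1$, and
$\Phi\ge\frac12(Z-4s_1^2c_1^2)$.
\item If $K=2$, $L>3$ and $s_l^2\le\frac14$, then
$\Phi>\frac34(Z-4s_1^2c_1^2)$.
\end{itemize}
By~\eqref{eq:Z}, $X\le\gamma_k+\delta$. If this is strict, then (1) follows
from~\eqref{eq:odd}. So does (2), from Lemma~\ref{lem:id}, because
$\lambda_jX+\gamma_k+\delta>(1+\lambda_j)X\ge0$.

Equality can only occur in the critical equilateral case, with $\lambda=1$
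(which is automatic for $n=4$). By~\eqref{eq:far} it forces $\delta=0$ and
$\sigma=-\Theta_l$. It also forces $k=1-l$, or $p=4$ and $k=l\pm1$. Since
$\Theta_k\ne\Theta_l$, the quadratic terms in Lemma~\ref{lem:id} still give
(1) and (2), unless $\sigma=\Theta_k$. In that case $x\in S^3$ lies on the
mirrors of $JR_lJ$ and $R_k$. When $p=4$, the reflection $R_l$ commutes with
$JR_lJ$ and exchanges $R_{l+1}$ and $R_{l-1}$. So in all cases $x$ is fixed
by a conjugate of $I_2I_1I_3I_1$, which we excluded.
\end{proof}

We say that an edge of $P$ \emph{controls} $x$ if it is a choice allowed in
Lemma~\ref{lem:dom}.

\begin{proof}[Proof of Proposition~\ref{prop:key}]
(1) By Lemma~\ref{lem:even}, we may assume that the edges are $e$ and
$R_ke$. If they lie in no polygon, then $c_k\ge1$, so
$\gamma_k\ge\nu|\Theta_k|^2$. On $H_e$ we have $X\le0$, and
$$F(R_ke)-F(o)=4c_k^2\bigl(\gamma_k+\delta+\tau^2B_k|\sigma-\Theta_k|^2\bigr)
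-(4c_k^2-2)X\ge0 .$$
Equality requires $\delta=\sigma=\Theta_k=0$. Then the mirrors of $J$ and
$R_k$ meet at $x\in S^3$, so $x$ is singular. (This is the two-sidedness of
Dirichlet domains of cyclic groups, compare~\cite{Ph}.)

(2) Let $e'$ be an edge at $o$ that is not in $P$. If $e'$ has parity
opposite to that of a controlling edge, then $F(e')>F(o)$ by
Lemma~\ref{lem:dom}(1). Otherwise $p\ge5$, and the same follows from
Lemmas~\ref{lem:ring}(2) and~\ref{lem:even}. So all edges at $o$ satisfy
$F\ge F(o)$, and it remains to exclude $x\in E(P')$ for $P'\ne P$.

Let $e_1\subset P$ and $e_2\subset P'$ control $x$. By
Lemma~\ref{lem:dom}(2), $e_1\not\subset P'$ and $e_2\not\subset P$. The two
edges have opposite parities. For $p\ge5$ this is Lemma~\ref{lem:even}, and
for $p\le4$ we can choose them so. Then Lemma~\ref{lem:dom}(1) gives
$F(e_1)<F(e_2)<F(e_1)$, a contradiction.
\end{proof}

\section{The complex hyperbolic Dirichlet domain}

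A \emph{well} for $x$ is a nonempty set $T$ of vertices, contained in one
cell, such that $F_x$ is constant on $T$ and strictly larger at all other
neighbors of vertices of $T$. Two wells for $x$ that share a vertex are
equal. If $T$ is a well for $x$, then for $(t',x')$ close to $(t,x)$ the
minima of $F_{x'}$ on $T$ form a well for $x'$. Put
$$\mathcal F=\{x: F_x(z)\ge F_x(o)\text{ for all neighbors $z$ of }o\}.$$

\begin{lem}\label{lem:well}
If $x\in\mathcal F$ is regular, then $o$ belongs to a well for $x$.
\end{lem}

\begin{proof}
We first make a claim about any regular $x$. Suppose that $z$ is a neighbor
of $o$ with $F(z)=F(o)$, and that $F\ge F(o)$ on every cell containing $o$
and $z$. Then all neighbors of $o$ with $F\le F(o)$ lie in one cell
containing $o$.

If $x$ lies in some $E(P)$, this is Proposition~\ref{prop:key}(2). Otherwise
$\{o,z\}$ is an edge. By Proposition~\ref{prop:key}(1), at most one other
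edge $e'$ has $F(e')\le F(o)$. It lies in a polygon with $\{o,z\}$, so
$F(e')=F(o)$. Thus $F\ge F(o)$ on all edges at $o$. As $x$ lies in no
$E(P)$, we get $F>F(o)$ at all far vertices. This proves the claim.

Now let $x\in\mathcal F$, and let $T$ consist of $o$ and its neighbors with
$F=F(o)$. By the claim, $T$ lies in a cell. For $z\in T\setminus\{o\}$, apply
the claim with the roles of $o$ and $z$ exchanged. The neighbors of $z$ with
$F\le F(z)$ then lie in a cell containing $o$, so they belong to $T$.
\end{proof}

\begin{thm}\label{thm:dirichlet}
For $0\le t\le t_A$, the representation $\Delta_t$ is discrete and faithful,
and $\mathcal F$ is its closed Dirichlet domain centered at $o$. Its domain
of discontinuity $\Omega_t$ consists of the regular points of $S^3$ that lie
in a translate of $\mathcal F$.
\end{thm}

\begin{proof}
Let $\mathcal Y$ be the set of pairs $(x,T)$, where $x\in\HH$ and $T$ is a
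well for $x$. By the remarks above, $\mathcal Y$ is a Hausdorff manifold on
which $G$ acts, and $\mathcal Y\to\HH$ is a local homeomorphism. Give
$\mathcal Y$ the pulled-back metric. By Lemma~\ref{lem:well}, $\mathcal Y$ is
covered by the translates of a copy of $\mathcal F\cap\HH$. The distance from
$x$ to $T$ is 1-Lipschitz on $\mathcal Y$, and its sublevel sets are compact
modulo $G$. So $\mathcal Y$ is complete, and the projection is a covering.

The set $\mathcal F\cap\HH$ is star-shaped about $o$. At the point
$\sigma=w=0$ we have $X=0$ and $\gamma_k>0$. Lemma~\ref{lem:id} and the claim
in Lemma~\ref{lem:well} then show that $\{o,Jo\}$ is a well for that point.
Hence $\mathcal Y$ is connected. Since $\HH$ is simply connected, every
$x\in\HH$ has exactly one well.

Near $x=o$, the well is $\{o\}$. So the map $G/D\to\HH$ is injective, with
discrete image. As $D$ acts faithfully, the representation is discrete and
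faithful. A global minimum of $F_x$ lies in a well, so $\mathcal F$ is the
Dirichlet domain.

If $x\in S^3$ has a well $T$, then all nearby points of $\HH$ have their well
inside $T$. So the orbit of $o$ does not accumulate at $x$. Conversely, if
$x\in\Omega_t$, then $x$ is regular, and $F_x$ is proper on the orbit, so it
has a minimum.
\end{proof}

This completes the proof of Theorem~\ref{thm:schwartz}.

\section{The manifold at infinity}

From now on $q<\infty$, and $\Gamma$ is the subgroup of words of even length.
Its torsion elements are conjugate to powers of the $x_i$, so they have
isolated fixed points. Put $M_t=\Gamma\backslash\Omega_t$. Wells persist when
$(t,x)$ varies. Hence the union of the sets $\{t\}\times\Omega_t$ is open,
$\Gamma$ acts on it freely and properly, and the $M_t$ are the fibers of a
submersion onto $[0,t_A]$.

\subsection{The axis of $W_A$}
Let $\ell$ be the intersection of the closed ball with the complex line
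spanned by $v$ and $n_2$. It is the complex axis of $W_A$ for $t<t_A$, and
the fixed point of $W_A$ for $t=t_A$.

\begin{lem}\label{lem:axis}
The set $\ell$ meets no $H_{e'}$ other than $H_e$ and $H_{R_2e}$. If
$x\in\ell$ satisfies $F(e),F(R_2e)\ge F(o)$, then $F>F(o)$ at all the other
neighbors of $o$.
\end{lem}

\begin{proof}
Write $x=(Y/\sqrt a,1)$ and $\omega_z=(1+\la x,z\ra)/2$. Then
$F(z)=|1-2\omega_z|^2F(o)$. For the endpoint of $ge$ we get
$\omega_{ge}=\la Y,gU\ra-a$. With $h=|\omega|^2-\RE\omega$, the set $H_{ge}$
is $\{h\le0\}$. The set $\widehat H_{ge}$ is
$\{h\le\mu(1-2\RE\omega-|\omega|^2/a)\}$, so it is contained in
$\{h\le\mu'\}$, where $\mu'=\mu/(1-2\mu)$.

\emph{Edges.} Since $R_2\ell=\ell$, it is enough to treat $ge$ where $g$ is
the rotation by $-2j\theta$, $j\ne0$. Put
$$f=c_{2+j}^2,\qquad f'=c_{2+2j}^2,\qquad S_j=\sin^2j\theta,\qquad
\Sigma=(1+a)S_j .$$
By~\eqref{eq:three}, $2\Sigma=1+\varepsilon+f'-2f+4S_jf$. On $\ell$ we have
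$Y=U'+Y_2n_2$, where $U'=U-\la U,n_2\ra n_2$ and $|Y_2|^2\le\varepsilon$.
Polarizing \eqref{eq:sin} gives $\RE\la U',gU\ra=(1+a)(1-S_j)-f$, and
$|\la U',gU\ra|^2=(a-\varepsilon)(1+a-f')$. So $\omega_{ge}$ ranges over a
disk of radius $\sqrt{\varepsilon f'}$, whose center $\omega_0$ satisfies
$$\RE\omega_0=1-\Sigma-f,\qquad
|\omega_0-\tfrac12|^2=\tfrac14+\varepsilon f'+H,\qquad H=\Sigma(4f-1)+f'-f.$$
Thus $\ell$ misses $\widehat H_{ge}$ provided that
\begin{equation}\label{eq:axis}
H>\mu'+\sqrt{(1+4\mu')\varepsilon f'} .
\end{equation}

Suppose $p\ge5$. Then $\mu'=\tan^2\frac\pi q$ for $q\ge6$, and $\mu'\le0.342$
always. Put $y=s_1^2$. By~\eqref{eq:Z},
$2(1+a)S\ge\varepsilon+4S(1-y)+y$.

If $j=-1$, or if $j=1$ and $p\ge6$, then $f'\ge f\ge1-y$
by~\eqref{eq:sin}. Bound the square root in~\eqref{eq:axis} by
$\frac12\varepsilon(4f-1)+\frac{(1+4\mu')f'}{2(4f-1)}$. The resulting
inequality is worst for $f'=f=1-y$, where it follows from
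$$(3-4y)\bigl(4S(1-y)+y\bigr)>2\mu'+\frac{(1+4\mu')(1-y)}{3-4y}.$$
For $q\ge8$, the left side exceeds $1.12$, since $S\ge\sin^2\frac\pi9$, and
the right side is below $0.95$. For $q=5,6,7$, the left side exceeds $1.79$,
since $S\ge y$, and the right side is below $1.65$.

For the other values of $j$, note that
$f'-\sqrt{(1+4\mu')\varepsilon f'}\ge-0.6\,\varepsilon$. So it suffices that
$\Sigma(4f-1)-f>0.342+0.6\,\varepsilon$. If $j\ne\pm1$, then
$S_j\ge4S\cos^2\theta$, so $\Sigma\ge0.82+1.3\,\varepsilon$, while
$f\ge0.65$. If $p=5$ and $j=1$, then $\Sigma\ge0.625+0.5\,\varepsilon$ and
$f\ge1$. In both cases the inequality holds.

Suppose $p\le4$. Then $S_j,f\ge\frac12$, and on $\ell$ we have
$$2\RE\omega_{ge}\le1-4S_jf-(\sqrt\varepsilon-\sqrt{f'})^2\le0 .$$
Equality requires $p=q=4$, $j=-1$ and $\varepsilon=f'$. Then
$H=2\varepsilon$, so \eqref{eq:axis} holds, and
$\RE(\omega_{ge}+\omega_{R_2ge})=2\RE\omega_0<0$. So in all cases $\ell$
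misses $H_{ge}$. Moreover $\RE\omega\le0$ on all edges other than $e$ and
$R_2e$, and at each point of $\ell$ equality holds for at most one of them.

\emph{Far vertices.} If the second assertion fails, then $x\in E(P)$ for
some $P$. Suppose first that $P$ contains $e$ or $R_2e$. By symmetry we may
take $P=P_l$. On $\ell$ we have $w=-\bar\zeta_2/\tau$. Hence
$|w|^2=1+\rho_2/\tau^2$ and
$|\Theta_l|^2=|\zeta_l-\zeta_2|^2+\rho_l\rho_2/\tau^2$. By~\eqref{eq:sep}
and~\eqref{eq:Z},
$$c_l^2c_2^2\,\gamma_l\ge Z-s_l^2(1+2\varepsilon)>0 .$$
This contradicts Lemma~\ref{lem:ring}(1).

Suppose now that $P$ contains neither edge. For $p\ge5$,
Lemma~\ref{lem:ring}(2) contradicts~\eqref{eq:axis}. For $p\le4$, observe
that a far vertex satisfies $z_j-o=\alpha(z_1-o)+\beta(z_{n-1}-o)$ with
$\alpha,\beta>0$, because the vertices form a convex plane polygon. So
$\RE\omega_{z_j}<0$, and $F(z_j)>F(o)$.
\end{proof}

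For $t<t_A$, the fixed points of $W_A$ cut the oriented circle
$\partial\ell$ into two arcs, which are exchanged by $R_2$. Let $\alpha_t$ be
the open arc that runs from the repelling point to the attracting one. When
$3<p$ and $q=r$, define $\ell'$ and $\alpha'_t$ in the same way from
$JR_{-1}=x_3x_1^{-1}$. When $p=q=r$, an isometry of order three permutes the
$I_i$ cyclically, and it provides a third arc, associated with $x_2x_3^{-1}$.

\begin{lem}\label{lem:link}
For $t<t_A$, these arcs lie in $\Omega_t$ and project to an embedded link
$L_t\subset M_t$.
\end{lem}

\begin{proof}
A power of $W_A$ moves any point of $\alpha_t$ to a point where
$F(e),F(R_2e)\ge F(o)$. By Lemma~\ref{lem:axis}, each point of $\alpha_t$
therefore has a well, consisting of one or two vertices $W_A^jo$. Suppose
$\alpha_t$ meets $g\alpha_t$, with $g\in\Gamma\setminus\la W_A\ra$. After
multiplying $g$ on both sides by powers of $W_A$, we may assume it is a
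nontrivial rotation in $D$.

By Lemma~\ref{lem:axis}, the lines $\ell$ and $g\ell$ are distinct. They are
exchanged by the involution $gR_2$, which must fix their common point. But
$gR_2$ maps $\alpha_t$ to the arc of $g\partial\ell$ opposite to
$g\alpha_t$. This is a contradiction.

If $q=r$, then $k_0=\frac12$, so there is an antiholomorphic involution
$\iota$ that commutes with $J$ and conjugates $R_k$ to $R_{1-k}$. Hence
Lemma~\ref{lem:axis} applies to $\ell'$ too. As $\iota$ reverses the
orientation of $\C$-circles, it maps $\alpha_t$ to the arc opposite to
$\alpha'_t$. For a rotation $g\in D$, the involution $g\iota$ exchanges
$\ell$ and $g\ell'$, and the same argument shows
$\alpha_t\cap g\alpha_t'=\emptyset$. When $p=q=r$, the remaining pairs of
components are disjoint by the cyclic symmetry.
\end{proof}

At $t=0$, the map sending a unit tangent vector $z'$ at $z\in H^2_\R$ to
$[z+iz']$ identifies $T^1H^2_\R$ with $\Omega_0$. It takes the orbits of the
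geodesic flow to arcs of $\C$-circles, see~\cite{FGW}. So $(M_0,L_0)$ is
$T^1O$ together with the link of Theorem~\ref{thm:main}.

\subsection{The cusps}
Fix $t_0$ and $k$ such that $c_k=1$ at $t_0$. Thus $k=0$ and $r=\infty$; or
$t_0=t_A$ and $k=2$; or $t_0=t_A$, $q=r$ and $k=-1$. Let $W=JR_k$, with fixed
point $\xi$ at $t_0$. At $\xi$, we have $F>F(o)$ at all neighbors of $o$
other than the endpoints of $e$ and $R_ke$. This follows from
Lemma~\ref{lem:axis} for $k=2,-1$, and from Lemma~\ref{lem:even} and
Proposition~\ref{prop:key}(2) for $k=0$. So for $t$ near $t_0$, the set
$\mathcal F\cap S^3$ coincides near $\xi$ with the slab
$$\{h_+\ge0,\ h_-\ge0\},\qquad
h_\pm=|\omega'\pm\omega''|^2-\RE(\omega'\pm\omega''),$$
where $\omega'+\omega''=\omega_e$ and $\omega'-\omega''=\omega_{R_ke}$.

The functions $\IM\omega'$, $\IM\omega''$, $\RE\omega''$ are coordinates on
$S^3$ near $\xi$, where $\omega'=\omega''=0$ at $t_0$. As $\RE\omega''$
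increases, $h_+$ decreases and $h_-$ increases. By the proof of
Proposition~\ref{prop:key}(1), the two walls of the slab are disjoint if
$c_k>1$, and touch only at the parabolic point if $c_k=1$. So the first two
coordinates and the height $h_+/(h_++h_-)$ identify the slab, near $\xi$,
with a disk times $[0,1]$. When $c_k=1$, we remove the parabolic point, and
the disk is punctured. The element $W$ glues one wall to the other.

Consequently $M_{t_0}$ has an end that fibers over the circle in punctured
disks. Choose a small smooth torus in this end that meets each fiber
transversally, in one circle around the puncture. Extend it to a smooth
family of tori in $M_t$, for $t$ near $t_0$. Each torus bounds a region that
we call a \emph{tube}. If $c_k=1$, the tube is a product end. If $c_k>1$, it
is a solid torus fibered in disks.

In the second case, the tube contains the corresponding component of $L_t$
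as a core. Indeed, for $k=2$ the circle $\partial\ell$ is
$\{\omega'=-\varepsilon,\ |\omega''|=c_2\sqrt\varepsilon\}$, and $\alpha_t$
is one of the halves cut out by the real axis. Along it, $h_++h_-$ is
constant and $h_+-h_-=-2(1+2\varepsilon)\RE\omega''$ is monotone. So the
component meets each disk fiber exactly once. The case $k=-1$ is symmetric.

We need one more observation, in which $o'\in\HH$ is any point that depends
continuously on $t$.

\smallskip
$(*)$ \emph{Let $t_n\to t_0$ and $y_n\to\xi$, where $y_n\in S^3$ is not fixed
by $W$ and lies in the Dirichlet domain of $\la W\ra$ centered at $o'$. Then
$y_n$ projects into the tube for large $n$.}
\smallskip

To see this, choose $j_n$ so that $y'_n=W^{j_n}y_n$ lies in the slab. It is
enough to show that $y_n'\to\xi$. Otherwise a subsequence converges to some
$y'\ne\xi$. The points $W^io'$ tend to $\xi$ as $|i|\to\infty$ and
$t\to t_0$, so $F_{y_n'}(W^io')\to\infty$ as $|i|,n\to\infty$. This function
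of $i$ has its minimum at $j_n$, so $j_n$ is bounded. That contradicts
$y_n\to\xi$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $t_0$, and choose small tubes as above. They are disjoint, since they
come from inequivalent points of $\mathcal F$. In the critical equilateral
case, we use instead the three images of the tube of $W_A$ under the cyclic
symmetry. By $(*)$, if that tube is small, one of its images lies in a small
tube for $JR_{-1}$. So the three images are pairwise disjoint.

Let $M_t'$ be the complement of the open tubes in $M_t$. We claim that the
union of the $M_t'$, over a small closed interval around $t_0$, is compact.
Represent a sequence of points of this union by points of
$\mathcal F\cap S^3$, and pass to a limit. If the limit is regular, it lies
in the domain of discontinuity, as required. If it is singular, an element of
$\Gamma$, possibly composed with a power of the cyclic symmetry, moves it to
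one of the points $\xi$. Here we use that each $\xi$ is fixed by a
reflection. Then $(*)$ shows that the sequence enters a tube, which is
impossible.

By Ehresmann's theorem, the $M_t'$ form a trivial bundle near $t_0$. For
$t_0<t_A$, this and Lemma~\ref{lem:link} show that the pair $(M_t,L_t)$ is
locally constant. For $t_0=t_A$, it shows that $M_{t_A}$ is homeomorphic to
$M_t\setminus L_t$ for $t<t_A$ close to $t_A$. So
$M_{t_A}\cong M_0\setminus L_0$. These homeomorphisms lift to the
$\Gamma$-coverings. Hence $\Omega_{t_A}$ is connected, and the holonomy maps
onto $\Gamma$. Hyperbolicity is proved in the next section.
\end{proof}

\section{Dehn fillings of the four-component chain link}

At $t=0$, the set $\mathcal F\cap H^2_\R$ is a $2p$-gon. The axis of $W_A$
crosses it perpendicularly, from one side to the side three steps further.
It is also perpendicular to the mirror of $R_2$, which makes an angle
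$(2-k_0)\theta\le\pi/2$ with $U$. So the axis passes between $o$ and the two
skipped sides, except when $p=3$ and $q=r$, where it passes through $o$.

Outside that case, $K_1$ is therefore the tangent lift of a figure eight
curve. Its two lobes surround the cone points of orders $p$ and $q$, and it
fills $O$. The same holds for $K_2$ and $K_3$, by symmetry, when they occur.
Cremaschi and Rodr\'iguez-Migueles~\cite[Theorem~1.3]{CR} proved that a link
in an orientable Seifert space over a hyperbolic 2-orbifold has hyperbolic
complement if it projects injectively to a filling geodesic multicurve. This
proves hyperbolicity in Theorem~\ref{thm:main}, except when $p=3$ and $q=r$.
In that case, pushing the geodesic slightly off the cone point is an isotopy
of $K_1$, and gives the same figure eight curve. So the proof below applies,
and the manifold is $N(q-2,q-2)$, which is hyperbolic for $q\ge4$
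by~\cite{MP}.

We use the following facts from~\cite[Sections~1 and~3.5]{MPR}. The manifold
$M_4$ is the exterior of the chain link L8n7. It has a symmetry that
preserves each cusp and acts on all slopes by
$\alpha\mapsto(\alpha-2)/(\alpha-1)$. Moreover
$M_4(-1,\alpha_1,\alpha_2,\alpha_3)=M_3(\alpha_1+1,\alpha_2,\alpha_3+1)$,
where the hyperbolic manifold $M_3$ is the mirror image of $N$.

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
Draw $O$ in the plane, with the point of order $r$ at infinity. The bundle of
directions over a large disk is a solid torus, which we embed in $S^3$ in the
standard way. Let $A_p,A_q$ be the fibers over the two finite cone points,
and let $A_r$ be the core of the complementary solid torus. On the boundary
of a neighborhood of each of them, let $m$ be a counterclockwise loop with
constant direction, and let $f$ be the fiber.

Along the boundary of a uniformizing disk at a cone point, a parallel vector
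field makes $-1$ turn relative to the radial direction. So $T^1O$ is obtained
by filling along
$$pm+(p-1)f,\qquad qm+(q-1)f,\qquad rm+(r+1)f .$$
The corresponding surgery coefficients are $\frac p{p-1}$, $\frac q{q-1}$ and
$\frac{r+1}r$.

The direction of a figure eight curve stays in an interval of length less
than $2\pi$. So $K_1$ is an unknot with a one-crossing diagram, and
$A_p,A_r,A_q,K_1$ form a closed chain. This chain differs from the untwisted
one by a half twist, so it is L8n7 or its mirror image. To decide which, fill
$A_p$ with slope $+1$, that is, along $m+f$. The lobe of $K_1$ around $A_p$,
closed up by a short arc of a fiber, then bounds a disk. Pushing across this
disk makes $K_1$ parallel to a curve on the boundary torus of $A_q$. So the
$+1$ filling is not hyperbolic. For the mirror image of L8n7 it would be $N$.
Hence
$$T^1O\setminus K_1=M_4\Bigl(\frac p{p-1},\frac{r+1}r,\frac q{q-1}\Bigr)
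=M_4(2-p,1-r,2-q).$$
For $p=3$, this is $M_3(2-r,2-q)=N(q-2,r-2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wrong}]
Here we allow $q=3$. Let $V$ be the manifold obtained from the chain link
exterior by filling only $A_p$ and $A_q$ as above. It is hyperbolic. For
$q\ge4$, this is Theorem~\ref{thm:main} with $r=\infty$. For $p=q=3$, it is
the Whitehead link complement $N(1)$.

For $j\in\Z$, let $V_j$ be obtained from $V$ by filling $A_r$ along
$rm+(r+1+jr)f$. Then $V_j$ is the complement of the knot $K_1$ in a Seifert
space over $O$. The projection to $O$ maps $\pi_1(V_j)$ onto
$\Gamma(p,q,r;\infty)$, which is discrete by Theorem~\ref{thm:schwartz}. It
kills the meridian of $K_1$, and sends a longitude to a conjugate of
$W_A^{\pm1}$. So the peripheral holonomy is cyclic unipotent.

By Thurston's Dehn filling theorem~\cite{Th}, the $V_j$ are hyperbolic for
large $|j|$, and their volumes converge to that of $V$ from below. They
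therefore fall into infinitely many homeomorphism classes, at most one of
which is that of the manifold at infinity.
\end{proof}

\end{document}
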